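\documentclass{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\loc}{loc}

\title[Generic soliton resolution for wave maps]{Generic global existence and soliton resolution for forced wave maps into the two-sphere}
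\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Wave maps, soliton resolution, generic solutions, blow-up, multi-solitons}

\begin{document}
\begin{abstract}
We study wave maps from $\RR^{1+2}$ into the two-sphere, with no symmetry and no bound on the energy, subject to an external force in a scale-invariant space. We fix any smooth initial data that are constant outside a compact set. We prove that for a residual set of forces the solution is global, and decomposes, as time goes to infinity continuously, into a free wave and ground state solitons with distinct velocities. We also determine which signs and velocities occur: an explicit quadratic form must be positive. In particular, solitons of opposite degrees survive together only if their relative Lorentz factor exceeds $3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns maps $u$ from Minkowski space $\RR^{1+2}$ into the unit sphere $\Sp\subset\RR^3$ that solve
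\begin{equation}\label{WM}
\Box u=(|\nabla u|^2-|\partial_tu|^2)u+f-(f\cdot u)u,\qquad \Box=\partial_t^2-\Delta,
\end{equation}
where $f$ is a given $\RR^3$-valued force. For $f=0$ this is the wave map equation, which conserves the energy
$$E(t)=\frac12\int_{\RR^2}|\partial u(t,x)|^2dx,\qquad \partial u=(\partial_tu,\nabla u).$$
The scaling $(u,f)\mapsto(u(\lambda\,\cdot),\lambda^2f(\lambda\,\cdot))$ preserves the equation, the energy and the $L^1_tL^2_x$ norm of $f$.

We fix $p\in\Sp$ and smooth initial data $(u_0,u_1)$ equal to $(p,0)$ outside a compact set. After scaling and translating, the initial time is $t=2$ and the compact set lies in the open unit disc. Let
$$\Gamma=\{t\geq2,\ |x|<t-1\},\qquad \rho=\sqrt{t^2-|x|^2}.$$
We denote by $\XX$ the Banach space of forces that vanish outside $\Gamma$, with the scale-invariant norm
$$\|f\|_{\XX}=\int_2^\infty\Big\|\frac t\rho f(t)\Big\|_{L^2(\RR^2)}dt .$$
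A \emph{weak solution} is a distributional solution of \eqref{WM} such that $\partial u$ is weakly continuous in $L^2$ and $E(t)\leq E(2)+\int_2^t\!\int f\cdot\partial_tu$.

Write $z=x_1+ix_2$, identify $p^\perp$ with $\CC$, and let $\Pi:\CC\cup\{\infty\}\to\Sp$ be the inverse stereographic projection, so that $\Pi(W)=p+2W+O(|W|^2)$. The ground state is the harmonic map
$$Q(x)=\Pi(1/z).$$
It has energy $4\pi$, and we orient $\Sp$ so that it has degree $1$. For $|\ell|<1$, let $\gamma=(1-|\ell|^2)^{-1/2}$ and let $Q_\ell$ be $Q$ contracted by the factor $\gamma$ in the direction of $\ell$. If $S\in O(3)$, $\lambda>0$ and $y\in\RR^2$, then $SQ_\ell((x-y-\ell t)/\lambda)$ is a wave map of energy $4\pi\gamma$ and degree $\det S$. We denote by $\QQ[\ell,S,\lambda,y]$ its space-time gradient at $t=0$.

\subsection{Background on soliton resolution for wave maps}
The soliton resolution conjecture asserts that a global wave map eventually splits into traveling harmonic maps and a linear wave. Duyckaerts, Kenig, Martel and Merle \cite{DKMM} proved this for co-rotational maps, together with the corresponding statement at a blow-up time. Jendrej and Lawrie \cite{JL} then treated all equivariance classes. In these settings the solitons are concentric and at rest. Arbitrarily long towers of them exist in the higher equivariance classes \cite{HK,KP}.

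Without symmetry, small energy solutions are global by work of Tao \cite{Tao} and Tataru \cite{Tat}. Sterbenz and Tataru \cite{ST1,ST2} showed that a solution that blows up or fails to scatter concentrates a harmonic map. Grinis \cite{Gr} obtained a decomposition into solitons inside the light cone, along a sequence of times. Duyckaerts, Jia, Kenig and Merle \cite{DJKM} described blow-up at energies slightly above $4\pi$. For the related energy-critical scalar equation, see \cite{DJKM2} and the recent preprints \cite{CHS,Conf}. It is shown in \cite{CHS} that the shape of an excited soliton need not converge.

\subsection{Background on generic solutions}
The conjecture has a second form, in which exceptional solutions are discarded and a simpler answer is expected: a \emph{generic} solution should contain only stable solitons (see \cite{Tao2}). For wave maps this raises three questions. Are generic solutions global? Do they contain only ground states? Can these ground states have arbitrary signs and velocities?

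Blow-up does occur \cite{KST,RS,RR}, and the regime of \cite{RR} is stable within its symmetry class. Merle, Rapha\"el and Rodnianski \cite{MRR} conjectured that it is unstable under general perturbations.

We take genericity with respect to the force. For the Navier--Stokes equations this point of view goes back to Fursikov \cite{Fu}, who proved that forces with a regular solution are dense in certain supercritical norms. Here the norm is critical, and the force can change the energy only by an amount proportional to its norm. Forced wave maps in one space dimension are studied in \cite{BJR}.

\subsection{Main results and ideas of proofs}
A \emph{configuration} $\cc$ is a family of $J\geq0$ signs $\iota_j\in\{\pm1\}$ and pairwise distinct velocities $\ell_j$, $|\ell_j|<1$. We associate to it the points $a_j=\ell_j/(1+\sqrt{1-|\ell_j|^2})$ of the unit disc $\DD\subset\CC$, and the real quadratic form on $\CC^J$
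\begin{equation}\label{defM}
\MM(b)=\sum_{\iota_j=\iota_k}\frac{b_j\bar b_k}{(1-a_j\bar a_k)^2}+\sum_{\iota_j\neq\iota_k}\re\frac{b_jb_k}{(a_j-a_k)^2},
\end{equation}
where the sums are over ordered pairs $(j,k)$. We say that $\cc$ is \emph{admissible} if $\MM$ is positive definite. The empty configuration is admissible.

\begin{theo}[Generic soliton resolution]\label{T:main}
Let $(u_0,u_1)$ be as above. There exists a dense $G_\delta$ subset $\GG$ of $\XX$ such that the following holds for all $f\in\GG$.

\noindent\textbf{Global existence.} Equation \eqref{WM} has a unique weak solution $u$ on $[2,\infty)$ with data $(u_0,u_1)$. It satisfies $\partial u\in C^0([2,\infty),L^2)$, and on bounded time intervals it is a limit in this norm of smooth solutions whose forces converge to $f$.

\noindent\textbf{Resolution.} There exist an admissible configuration $(\iota_j,\ell_j)_{1\leq j\leq J}$, a finite energy solution $v_L$ of $\Box v_L=0$, and parameters
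$$S_j(t)\in O(3),\quad\det S_j(t)=\iota_j,\qquad \lambda_j(t)=o(t),\qquad x_j(t)=\ell_jt+o(t),$$
such that
\begin{equation}\label{resolution}
\lim_{t\to\infty}\Big\|\partial u(t)-\partial v_L(t)-\sum_{j=1}^J\QQ[\ell_j,S_j(t),\lambda_j(t),x_j(t)]\Big\|_{L^2(\RR^2)}=0 .
\end{equation}
\end{theo}

Admissibility is the only restriction, in the following sense.

\begin{theo}[Occurrence of admissible configurations]\label{T:occur}
Let $(\iota_j,\ell_j)_j$ be admissible and $\eta>0$. There exist initial data with energy at most $4\pi\sum_j\gamma_j+\eta$, and a nonempty open set $U\subset\{\|f\|_\XX<\eta\}$, such that for all $f\in U\cap\GG$ the final configuration has signs $\iota_j$ and velocities within $\eta$ of $\ell_j$.
\end{theo}

The first sum in \eqref{defM} is given by the Bergman kernel of the disc, so every configuration with equal signs is admissible. Two solitons of opposite signs are admissible exactly when $|a_1-a_2|^2>(1-|a_1|^2)(1-|a_2|^2)$, that is, when their relative Lorentz factor satisfies
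\begin{equation}\label{three}
\gamma_1\gamma_2(1-\ell_1\cdot\ell_2)>3 .
\end{equation}
For $f=0$, maps of degree zero scatter below the energy $8\pi$ of two solitons at rest \cite{LO}. The generic threshold is higher.

\begin{coro}[Generic threshold in degree zero]\label{C:threshold}
If $u_0$ has degree $0$ and the data have energy less than $8\sqrt2\,\pi$, then $J=0$ for all sufficiently small $f\in\GG$. The constant is sharp: for every $\eta>0$ there exist degree zero data with energy less than $8\sqrt2\,\pi+\eta$, and an open set of forces of norm less than $\eta$, on which $J=2$ for $f\in\GG$.
\end{coro}

\begin{remark}
The set $\GG$ contains arbitrarily small forces, but it need not contain $0$. Theorem \ref{T:main} does not show that generic \emph{data} give global solutions of the unforced equation, and it does not settle the conjecture of \cite{MRR}. The force is used in an essential way in Section \ref{S:removal}. The stability estimate of Proposition \ref{P:stability}, on the other hand, holds for all small forces, including $f=0$.
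\end{remark}

The proof has three parts.
\begin{itemize}
\item \emph{Removal of singularities.} When a bubble appears, we multiply the solution by a field of rotations that makes a ground state collapse in an explicit way. We stop the collapse at a very small scale and carry the soliton along a timelike line. Both operations require arbitrarily small forces, and the rest of the solution has less energy, so the procedure ends.
\item \emph{Selection of the velocities.} In hyperbolic coordinates \eqref{WM} is a damped wave map equation, with a decreasing energy that we call the mass. The form $\MM$ is the second order term of the mass near $J$ concentrated solitons. If $\MM$ has a negative direction, a small force pushes the mass below $4\pi J$ and solitons disappear.
\item \emph{Stability for all times.} If $\MM$ is positive, a virial identity shows that the energy between the solitons is integrable with respect to $dt/t$. Each soliton then keeps its energy, momentum and degree.
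\end{itemize}
Interaction matrices that govern concentration are classical in critical elliptic problems \cite{BLR}. For bubbles on the disc, expansions close to those of Section \ref{S:form} are due to Chanillo and Malchiodi \cite{CM}, in the setting of $H$-systems. The monotonicity of the mass is that of \cite{Gri,ST2}, and we use throughout the conservation law of Shatah \cite{Sh}.

\subsection{Outline of the paper}
Section \ref{S:prelim} collects notations and known results. In Section \ref{S:removal} we remove singularities and prove the first part of Theorem \ref{T:main}. Section \ref{S:form} studies the form $\MM$, and Section \ref{S:stability} proves the stability of admissible configurations. The proofs of the main results are completed in Section \ref{S:resolution}. Appendices \ref{A:local} and \ref{A:radiation} contain a local compactness lemma and an estimate near the light cone.

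\section{Preliminaries}\label{S:prelim}
\subsection{Notations}
For a map $u$ into $\Sp$ we let
$$\omega_\mu=u\times\partial_\mu u,\qquad g[u]=u\times\Box u=\partial_t\omega_0-\partial_1\omega_1-\partial_2\omega_2 .$$
Then $\omega_\mu\cdot\omega_\nu=\partial_\mu u\cdot\partial_\nu u$, and \eqref{WM} is equivalent to $g[u]=u\times f$. We write $\langle A,B\rangle=A_0B_0-A_1B_1-A_2B_2$. For a field of rotations $R$,
\begin{equation}\label{rot}
R^{-1}g[Rw]=g[w]+w\times\big(2\langle R^{-1}\partial R,\partial w\rangle+R^{-1}(\Box R)w\big).
\end{equation}

A \emph{trajectory} is a smooth map $u:I\times\RR^2\to\Sp$, where $I\subset[2,\infty)$ is an interval, such that $u-p$ has compact support in $\Gamma$ on compact time intervals. It solves \eqref{WM} with the force $g[u]\times u$. We call $\|g[u]\|_\XX$ its \emph{cost}. The variation of $\sqrt E$ is bounded by the cost.

Two trajectories with the same Cauchy data at a common endpoint can be joined. Indeed the union is $C^{1,1}$, and mollifying it near the junction and projecting on $\Sp$ changes $g$ by an arbitrarily small amount in $\XX$. We do this without further mention.

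The following lemma is the weak-strong argument of Struwe \cite{St}.

\begin{lemma}\label{L:ws}
Let $v$ be a trajectory on $[t_0,T]$ that solves \eqref{WM} with a bounded force $f_v$. Let $u$ be a weak solution with force $f$, and $d=u-v$. Then
$$\sup_{[t_0,T]}\|(d,\partial d)(t)\|_{L^2}\leq C(v,f_v)\big(\|(d,\partial d)(t_0)\|_{L^2}+\|f-f_v\|_{L^1L^2}\big).$$
For smooth $u$ and $v$, the same holds with all norms restricted to a truncated backward light cone.
\end{lemma}
\begin{proof}
Let $\mu_u=|\nabla u|^2-|\partial_tu|^2$. Since $u\cdot\partial_tu=v\cdot\partial_tv=0$,
$$(\mu_uu-\mu_vv)\cdot\partial_td=-(\mu_u-\mu_v)\,d\cdot\partial_tv+\mu_v\,d\cdot\partial_td .$$
As $|d|\leq2$, this is $O(|d|^2+|\partial d|^2)$. The forces contribute $O((|f-f_v|+|d|)|\partial_td|)$ to $\Box d\cdot\partial_td$, and Gr\"onwall's lemma applies. For a weak solution one gets the same integral inequality by expanding $\|\partial d\|_{L^2}^2$, using the energy inequality, and testing the equation of $u$ against $\partial_tv$.
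\end{proof}

\subsection{Bubbling, scattering and rigidity of the ground state}
\begin{prop}[\cite{ST1,ST2}]\label{P:ST}
Let $u$ be a trajectory with $g[u]=0$ on its maximal interval $[t_0,T_+)$. One of the following holds.

\noindent\textbf{Bubbling.} There exist space-time points $P_n$ and scales $r_n$ such that $u(P_n+r_n\,\cdot)$ converges in $H^1_{\loc}(\RR^{1+2})$ to a Lorentz transform of a nonconstant finite energy harmonic map. For every $M$ and large $n$, the ball $B(P_n,Mr_n)$ lies in $\Gamma\cap\{t_0<t<T_+\}$, and $t/\rho$ is bounded on it by a constant independent of $M$ and $n$.

\noindent\textbf{Scattering.} $T_+=\infty$, the pair $(u-p,\partial_tu)$ is bounded in $\dot H^s\times\dot H^{s-1}$ for $s$ close to $1$, and $\|\partial u(t)-\partial v_L(t)\|_{L^2}\to0$ for a finite energy free wave $v_L$.
\end{prop}

We indicate how this statement follows from the references. By \cite[Theorems 1.3 and 1.5]{ST2}, either a bubble forms, or the energy dispersion becomes arbitrarily small. In the first case the convergence extends from a time slab to all compact sets by Lemma \ref{L:ws}.

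In the second case, $u$ is global, and by \cite[Theorem 4.1]{ST1} its dyadic pieces satisfy the frequency envelope bound $\|P_ku\|_{S_k}\lesssim2^{-\sigma|k|}$ for some $\sigma>0$. This gives the Sobolev bounds. The envelope is summable, so the null form and product estimates of \cite[Theorem 3]{Tao} (see also \cite[Section 2]{ST1}) give $\sum_k\|P_k\Box u\|_{N_k}<\infty$. The Duhamel operator is bounded from $N_k$ to the energy space, and functions in $L^1L^2$ are dense in $N_k$. Hence $u$ scatters in the usual sense, as in the Besov theory of \cite{Tat0}.

\begin{prop}[\cite{BMS,Top}]\label{P:rigid}
If $v\in\dot H^1(\RR^2,\Sp)$ has degree $\iota=\pm1$, there exist $S\in O(3)$ with $\det S=\iota$, $\lambda>0$ and $y\in\RR^2$ such that
$$\int\big|\nabla\big(v-SQ((\cdot-y)/\lambda)\big)\big|^2\leq C\Big(\frac12\int|\nabla v|^2-4\pi\Big).$$
\end{prop}
We will apply this to maps defined on a disc of radius $r$ for which $r\oint|\nabla v|^2$ is small on the boundary. Such a map extends to the plane with additional energy $O(r\oint|\nabla v|^2)$, the extension being constant outside the double disc. We call this \emph{capping}.

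\subsection{Hyperbolic coordinates and the mass}\label{SS:mass}
Let $\tau=\log\rho$ and $\zeta=z/(t+\rho)\in\DD$. We regard $\DD$ as the hyperbolic plane $\HH$, with area element $dA$. Then $dt\,dx=\rho^3d\tau\,dA$, and the ray $x=\ell_jt$ is $\zeta=a_j$. Equation \eqref{WM} states that the tangential parts of $\partial_\tau^2u+\partial_\tau u-\Delta_{\HH}u$ and of $F=\rho^2f$ agree. With gradients and divergences taken on $\HH$, let
$$e=\tfrac12(|\partial_\tau u|^2+|\nabla u|^2),\qquad m=\partial_\tau u\cdot\nabla u,\qquad \mathsf T=\nabla u\otimes\nabla u-\tfrac12|\nabla u|^2\,\mathrm{Id}.$$
A smooth solution satisfies
\begin{equation}\label{laws}
\begin{aligned}
\partial_\tau e&=\dv m-|\partial_\tau u|^2+F\cdot\partial_\tau u,\\
\partial_\tau m+m&=\dv\mathsf T+\tfrac12\nabla|\partial_\tau u|^2+F\cdot\nabla u .
\end{aligned}
\end{equation}
We let $\HHH(\tau)=\int e\,dA$ and $K(\tau)=\int|\partial_\tau u|^2dA$. For a trajectory, $u(\tau)-p$ has compact support in $\HH$.

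Let $\nn=\rho^{-1}(t\partial_t+x\cdot\nabla_x)$. The \emph{mass} is
$$H(t)=\int_{\RR^2}\Big(\frac t{2\rho}|\partial u|^2+\partial_tu\cdot\frac{x\cdot\nabla_xu}\rho\Big)dx .$$
Its density is nonnegative. The quantities $H$ and $\HHH$ are fluxes of the same current, and the first line of \eqref{laws} reads
\begin{equation}\label{mono}
H(t_2)-H(t_1)=\int_{t_1}^{t_2}\!\!\int\Big(f\cdot\nn u-\frac{|\nn u|^2}\rho\Big)dx\,dt .
\end{equation}
The weight in the definition of $\XX$ ensures that
\begin{equation}\label{force}
\iint|F||\partial_\tau u|\,d\tau dA=\iint|f||\nn u|\,dtdx\lesssim\|f\|_\XX\sup\sqrt E,\qquad\iint|F|\,d\tau dA\lesssim\|f\|_\XX .
\end{equation}

\begin{lemma}\label{L:zero}
In the scattering case of Proposition \ref{P:ST}, $\HHH(\tau)\to0$ and $H(t)\to0$.
\end{lemma}
\begin{proof}
Both functions are nonincreasing, and $K$ is integrable. They have the same limit, since each hyperboloid meets $\Gamma$ in a bounded time interval. The energy of a free wave in $\{|x|\leq\kappa t\}$ tends to $0$ for $\kappa<1$. Hence the contribution of a compact subset of $\HH$ to $\int_\tau^{\tau+1}\HHH$ tends to $0$.

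The flux of the energy $E$ through a hyperboloid is at least $\int\frac t{2\rho}(|\nabla u|-|\partial_\tau u|)^2dA$. So the region $t/\rho\geq M$ contributes $O(K+E/M)$ to $\HHH$. Let $\tau\to\infty$ and then $M\to\infty$.
\end{proof}

\section{Removal of singularities}\label{S:removal}
\subsection{A model collapse}
We will estimate forces in the rest frame of a soliton. If $g$ is supported in a space-time ball of radius $L$, then
\begin{equation}\label{atom}
\|g\|_{L^1L^2}\lesssim L^{1/2}\|g\|_{L^2_{t,x}}
\end{equation}
in every inertial frame, with a constant that depends only on the relative velocity.

\begin{lemma}\label{L:model}
Let $u=\Pi(\beta/z)$, where $\beta(t,x)$ is complex-valued. Assume that on some set, for constants $0<\lambda\lesssim L$,
$$|\beta|+|z|\approx\lambda+|z|,\qquad|\beta|+L|\partial\beta|+L^2|\partial^2\beta|\lesssim\lambda,\qquad|\partial_{\bar z}\beta|\lesssim\lambda|z|/L^2 .$$
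Then $|g[u]|\lesssim\lambda L^{-2}(\lambda+|z|)^{-1}$ on this set. If the set has diameter $O(L)$, it contributes $O((\lambda/L)^{1/2})$ to $\|g[u]\|_{L^1L^2}$.
\end{lemma}
\begin{proof}
With $W=\beta/z$,
$$|g[u]|=\frac2{1+|W|^2}\Big|\Box W-\frac{2\overline W\langle\partial W,\partial W\rangle}{1+|W|^2}\Big| .$$
Moreover
$$\Box W=\frac{\Box\beta}z+\frac{4\partial_{\bar z}\beta}{z^2},\qquad\langle\partial W,\partial W\rangle=\frac{\langle\partial\beta,\partial\beta\rangle}{z^2}+\frac{4\beta\partial_{\bar z}\beta}{z^3}.$$
These are $O(L^{-2}\lambda/|z|)$ and $O(L^{-2}\lambda^2/|z|^2)$ respectively, and $1+|W|\approx1+\lambda/|z|$. This gives the pointwise bound. The last assertion follows from \eqref{atom}.
\end{proof}

Fix a smooth radial function $0\leq\chi\leq1$ on $\RR^2$, equal to $1$ for $|y|\leq1/4$ and to $0$ for $|y|\geq1/2$. For $c>0$ let
$$Z_c(t,x)=\Pi\big(c\,\beta_*(t,x)/z\big),\qquad\beta_*=\begin{cases}\chi(x/t)|t|^{3/2}&t<0,\\0&t\geq0.\end{cases}$$
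This is a truncated ground state that collapses at the origin, after which the map equals $p$. By Lemma \ref{L:model} on dyadic time intervals, its cost near the origin is finite, and is $O(c^{1/2})$ for small $c$.

A \emph{singular trajectory} is defined like a trajectory, except at finitely many points. Near each of these, in some inertial frame centered at the point, it equals either $S Z_c(t,x)$ or $SZ_c(-t,x)$, with $S\in O(3)$. We speak of an \emph{absorption point} in the first case and of an \emph{emission point} in the second. The velocity of the point is that of the frame, and its sign is $\det S$.

\subsection{Capture of a ground state}
\begin{prop}\label{P:capture}
Let $u$ be in the bubbling case of Proposition \ref{P:ST}. Let $\eps>0$, and let $\mathcal V_{+1},\mathcal V_{-1}$ be dense sets of velocities. There exists a singular trajectory on an interval $[t_0,t_1]$, equal to $u$ near $t_0$ and of cost less than $\eps$, with the following property. Its only singular point is an absorption point at time $t_1$, with some sign $\iota$ and with velocity in $\mathcal V_\iota$.
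\end{prop}
\begin{proof}
Finite energy harmonic maps into $\Sp$ are rational functions of $z$ or $\bar z$. We rescale, pass to the rest frame of the bubble, and apply an element of $O(3)$, of determinant $\iota$. We obtain smooth wave maps $u_n$ that converge in $H^1_{\loc}$ to $\Phi=\Pi(A/B)$, where $A$ and $B$ are coprime polynomials in $z$, $A\neq0$ and $\deg A<\deg B$. This convergence persists if the frame is changed by $o_n(1)$. We may therefore assume that the $n$-th frame has velocity in $\mathcal V_\iota$.

\smallskip\noindent\emph{Step 1. Deformation of $\Phi$.}
Choose $q\in\CC$ such that $B-qA$ has a simple zero. After a translation, this zero is $z=0$. Write $B-qA=zB_1$ and $a=A/B_1$, so that $a(0)\neq0$. Let $0<\sigma<1$, and for $s\in[0,1]$ let
$$A_s=\sigma^sA,\qquad B^s=B-sqA,\qquad\Phi_s=\Pi(A_s/B^s).$$
These are harmonic maps, and $|\partial_s^k\nabla^l(\Phi_s-p)|\lesssim_\sigma(1+|x|)^{-1-l}$.

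Let $\psi(t,x)=\psi_1(t)\psi_2(x)$ be a compactly supported cutoff, equal to $1$ near the origin. Take $s=\psi((t,x)/M)$. The resulting map has $|g|\lesssim_\sigma M^{-2}(1+|x|)^{-1}$, since $\nabla s$ is supported in $\{|x|\gtrsim M\}$. By \eqref{atom}, its cost tends to $0$ as $M\to\infty$.

Near the origin this map is $\Pi(\sigma a/z)$. We choose the support of $\psi$ so small that $|a/a(0)-1|<1/2$ on it, and there we replace $\sigma a$ by
$$\beta=\sigma\big((1-\psi)a+\psi\,a(0)\beta_*\big).$$
We only consider the result on a region $D=\{t\leq\kappa|x|\}$, where $\kappa<1$ is such that $D$ contains the past of the origin for the original time function. By Lemma \ref{L:model}, this second modification costs $O(\sigma^{1/2})$.

Fixing $\sigma$ small and then $M$ large, we obtain a map $Z=\Pi(\widetilde A/\widetilde B)$ on $D$ of arbitrarily small cost. Here $\widetilde B=B^s$, and $\widetilde A$ equals $\beta B_1$ on the support of $\psi$ and $A_s$ elsewhere. The map $Z$ equals $\Phi$ outside a compact set and has an absorption point at the origin.

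Let $\mathsf r(A,B)$ be the rotation of $\Sp$ given by $W\mapsto(\overline BW+A)/(-\overline AW+B)$, and let $R=\mathsf r(\widetilde A,\widetilde B)\mathsf r(A,B)^{-1}$. Then $R\Phi=Z$, the field $R$ is smooth on $D\setminus\{0\}$, and $R=\mathrm{Id}$ outside a compact set $D_0\subset D$. Furthermore,
\begin{equation}\label{boundR}
|\partial R|\lesssim\vartheta,\qquad|\partial^2R|\lesssim\vartheta^2,\qquad\vartheta=(|t|^{3/2}+|x|)^{-1}.
\end{equation}

\smallskip\noindent\emph{Step 2. Choice of the collapse point.}
Write $X=(t,x)$. Let $w$ be smooth and $d=w-\Phi$. By \eqref{rot} and \eqref{boundR},
$$|g[Rw]|\leq|g[w]|+|g[Z]|+C\mathbf 1_{D_0}(\vartheta|\partial d|+\vartheta^2|d|).$$
By \eqref{atom} on dyadic balls, the cost of the last term is bounded by a constant times the square root of
\begin{equation}\label{junk}
\int_{D_0}|X|^{1/2}\big(\vartheta^2|\partial d|^2+\vartheta^4|d|^2\big)dX .
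\end{equation}
A direct computation gives
\begin{equation}\label{finite}
\int_{D_0}|X|^{1/2}\big(\vartheta^2+|X|^2\vartheta^4\big)dX<\infty .
\end{equation}

Let $e_n=u_n-\Phi$. For $Y\in\RR^{1+2}$, take $w=S_Y^{-1}u_n(\cdot+Y)$, where $S_Y$ is a rotation of least angle that sends $\Phi(0)$ to $u_n(Y)$. Then $d(0)=0$. With $\nu=|Y|+|e_n(Y)|$, we have
$$|\partial d(X)|\lesssim|\partial e_n(X+Y)|+\nu,\qquad|d(X)|\lesssim|e_n(X+Y)-e_n(Y)|+\nu|X| .$$
Average over $|Y|\leq\varrho$. The mean of $|\partial d(X)|^2+|X|^{-2}|d(X)|^2$ is $O(\varrho^2+\varrho^{-3}\|e_n\|_{H^1}^2)$, where the norm is taken on a fixed ball. In view of \eqref{finite}, we can choose $\varrho$, then $n$, and then $Y$, so that \eqref{junk} is arbitrarily small.

\smallskip\noindent\emph{Step 3. Conclusion.}
Now $w$ is a fixed smooth wave map, and $w(0)=\Phi(0)$. Let $w_r$ be the projection on $\Sp$ of $\Phi+(1-\psi(X/r))d$. It equals $\Phi$ near the origin, and equals $w$ for $|X|\gtrsim r$. Uniformly in $r$,
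$$|w_r-\Phi|\lesssim|X|,\qquad|\partial w_r|\lesssim1,\qquad|g[w_r]|\lesssim r^{-1}\mathbf 1_{|X|\lesssim r}.$$
As $r\to0$, the cost of $w_r$ tends to $0$. The change in \eqref{junk} also tends to $0$, by \eqref{finite}. The map $S_YRw_r$ equals $u_n(\cdot+Y)$ outside $D_0$, and equals $S_YZ$ near the origin. Returning to the original coordinates, we obtain the required singular trajectory.
\end{proof}

\begin{prop}\label{P:surgery}
Given the Cauchy data of a trajectory at a time $t_0$, and $\eps>0$, there exists a singular trajectory on $[t_0,\infty)$ with these data and with cost less than $\eps$, which is a scattering wave map for large $t$. It has no emission point. The signs and velocities of its absorption points form a configuration with $\det\MM\neq0$.
\end{prop}
\begin{proof}
Solve the unforced equation. If the solution does not scatter, apply Proposition \ref{P:capture}. At time $t_1$ we obtain smooth data, constant near the absorption point, and we start again. The collapsing soliton has degree $\pm1$, so it carries away an energy at least $4\pi$. If the costs are chosen small, the process therefore ends after finitely many steps.

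Suppose that the points already constructed form a configuration with $\det\MM\neq0$. Add a point $a$, with either sign. The new determinant is a real analytic function of $a$ on the connected set $\DD\setminus\{a_j\}$. It does not vanish for $|a|$ close to $1$, since the new diagonal block $(1-|a|^2)^{-2}\mathrm{Id}$ tends to infinity while the other entries stay bounded. So its nonvanishing set is dense, and we use it to define $\mathcal V_{\pm1}$.
\end{proof}

\subsection{Transport of a small soliton}
To each absorption point we attach the future half-line that starts from it with its velocity. We only allow emission points that lie on exactly one of these lines and have its velocity and sign. The line then stops there.

\begin{prop}\label{P:hold}
Let $w$ be such a singular trajectory on $[t_0,T]$. There exist trajectories $u_n$, equal to $w$ outside neighborhoods that shrink to the lines, such that $\|g[u_n]-g[w]\|_\XX\to0$. Consider a compact time interval that contains no singular point, and on which the lines $x=y_j(t)$ are disjoint. Uniformly on this interval,
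\begin{equation}\label{closeness}
\Big\|\partial u_n(t)-\partial w(t)-\sum_j\QQ[\ell_j,S_j(t),\lambda_{j,n},y_j(t)]\Big\|_{L^2}\to0,
\end{equation}
where $\lambda_{j,n}\to0$, and $\det S_j(t)$ is the sign of the line.
\end{prop}
We call the $u_n$ \emph{regularizations} of $w$.

\begin{proof}
We treat the lines one at a time, beginning with the one that starts last. It suffices to consider one line, near which $w$ is smooth except at the endpoints. In its rest frame the line is $\{x=0,\ 0\leq t\leq t_e\}$. Choose a smooth path $S(t)\in O(3)$ with $S(t)p=w(t,0)$. We can take it constant near each singular endpoint, and equal there to the matrix of the model.

Let $\eta_\varrho(x)$ be a logarithmic cutoff, equal to $0$ for $|x|\leq\varrho^2$ and to $1$ for $|x|\geq\varrho$. For $0\leq t\leq t_e$, replace $w(t,x)$ by $w(t,\eta_\varrho(x)x)$. This changes nothing near the singular endpoints, where $w$ is constant for these times. In the tube $|x|\leq\varrho$, the new map has
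$$|g|\lesssim1+\frac{\mathbf 1_{|x|\geq\varrho^2}}{|x||\log\varrho|},$$
which tends to $0$ in $L^2_{t,x}$ of the tube as $\varrho\to0$.

The map now equals $S(t)p$ for $|x|\leq\varrho^2$. Let $r\ll\varrho^2$. For $|x|\leq\varrho^2$ and $-r\leq t\leq t_e+r$, we replace it by
$$S(t)\,\Pi\big(\lambda(t)\chi(x/L(t))/z\big).$$
Here $\lambda$ and $L\leq\varrho^2$ continue smoothly the corresponding parameters of the models, and
$$\lambda\approx r^{3/2},\quad L\approx\min\big(\varrho^2,r+\dist(t,\{0,t_e\})\big),\quad|\lambda^{(k)}|\lesssim\lambda L^{-k},\quad|L^{(k)}|\lesssim L^{1-k}.$$
We take $\lambda$ and $L$ constant wherever $S$ is not. If there is no emission point, the conditions at $t_e$ are omitted.

By Lemma \ref{L:model}, summed over dyadic values of $L$, the cost of the second factor tends to $0$ as $r\to0$. In \eqref{rot}, the term with $S'$ vanishes, and the term with $S''$ is bounded and supported in the tube. It remains to let $r\to0$ and then $\varrho\to0$. The convergence \eqref{closeness} follows from the explicit formulas.
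\end{proof}

\subsection{Generic global existence}
Let $\mathcal R_T$ be the set of $f\in\XX$ that are bounded on $[2,T]$, and for which \eqref{WM} is solved on $[2,T]$ by a trajectory with data $(u_0,u_1)$.

\begin{prop}\label{P:dense}
For all $T$, the set $\mathcal R_T$ is dense in $\XX$.
\end{prop}
\begin{proof}
It suffices to approximate a smooth $f$ with compact support in $\Gamma$. Let $t_k=2+kh$. Suppose that $u$ has been constructed up to time $t_k$. Propositions \ref{P:surgery} and \ref{P:hold} give a trajectory $w$ on $[t_k,t_{k+1}]$ with the same data at $t_k$ and with cost at most $h^2$.

Let $\bar u$ be the mollification of $u(t_k)$ at scale $\nu$, and let $\Omega=\bar u\times f(t_k)$. Continue $u$ by $u=Rw$, where $R$ is the rotation with vector $\frac12(t-t_k)^2\Omega$. By \eqref{rot},
$$|g[u]-u\times f|\lesssim|g[w]|+|\bar u-w|+C_\nu h(1+|\partial w|),$$
and the left-hand side is supported in a fixed bounded set.

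As long as the energy is bounded, $\|\bar u-w(t)\|_{L^2}\lesssim\nu+h$. So $\|g[u]-u\times f\|_\XX\lesssim_T\nu+C_\nu h$ on the part of $[2,T]$ already constructed. Choosing $\nu$ and then $h$ small, we see by induction that the energy remains bounded in terms of the data and $f$. Finally, $u$ solves \eqref{WM} with the force $f+(g[u]-u\times f)\times u$.
\end{proof}

\begin{proof}[Proof of the global existence in Theorem \ref{T:main}]
Let $f_v\in\mathcal R_n$, with solution $v$. By Lemma \ref{L:ws} there exists $r_v\leq1/n$ such that every weak solution on $[2,n]$ with force in $B(f_v,2r_v)$ is within $1/n$ of $v$, in the norm of that lemma. Let
$$\GG_0=\bigcap_{n\geq3}\ \bigcup_{f_v\in\mathcal R_n}B(f_v,r_v).$$
This is a dense $G_\delta$ set. If $f\in\GG_0$, choose $v_n$ with $f\in B(f_{v_n},r_{v_n})$. For large $n'$ we have $f_{v_{n'}}\in B(f_{v_n},2r_{v_n})$. Hence $(v_n)$ is a Cauchy sequence on each bounded time interval. Its limit $u_f$ is a weak solution with $\partial u_f$ continuous in $L^2$. Any weak solution with force $f$ is the limit of the same sequence.
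\end{proof}

\section{The interaction form}\label{S:form}
Fix a configuration. The Dirichlet integral is conformally invariant, so we use the flat metric on $\DD$ in this section. For $b\in\CC^J$ let
$$F_\pm(\zeta)=\sum_{\iota_j=\pm1}\frac{b_j}{\zeta-a_j}-\sum_{\iota_j=\mp1}\frac{\bar b_j\zeta}{1-\bar a_j\zeta},\qquad w_b=F_++\overline{F_-}.$$
The function $w_b$ is harmonic outside the points $a_j$, and vanishes on $\partial\DD$. Its singular part at $a_j$ is $b_j/(\zeta-a_j)$ if $\iota_j=1$, and the complex conjugate of this if $\iota_j=-1$. We call it a \emph{dipole of type $\iota_j$}. This is the form of the tail of a ground state of degree $\iota_j$ that tends to $p$ at infinity. Differentiating $F_\pm$, we find
\begin{equation}\label{Mres}
\MM(b)=-\sum_j\re\big(b_jF'_{-\iota_j}(a_j)\big).
\end{equation}

Let $\Omega_r=\DD\setminus\bigcup_jD(a_j,r)$. If $w(a_j+re^{i\theta})=\sum_kw_ke^{ik\theta}$, then $A_j(w,r)=-\iota_j\pi\sum_kk|w_k|^2$ is the signed area enclosed by this curve. Let
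$$\mathcal Q_r(w)=\frac12\int_{\Omega_r}|\nabla w|^2-\sum_jA_j(w,r).$$

\begin{lemma}\label{L:renorm}
For $h\in H^1_0(\DD,\CC)$,
$$\lim_{r\to0}\mathcal Q_r(w_b+h)=2\pi\MM(b)+\frac12\int_\DD|\nabla h|^2 .$$
\end{lemma}
\begin{proof}
By Green's formula, all the terms that contain $w_b$ reduce to the small circles. Consider a point with $\iota_j=1$, the other case being symmetric. Let $c=F_-'(a_j)$. The coefficient of $e^{-i\theta}$ in $w_b$ is $b_j/r+\bar cr$, and the other nonconstant modes are $O(r)$.

So the circle contributes $\pi|b_j|^2/r^2+O(r^2)$ to $\frac12\int|\nabla w_b|^2$, whereas
$$A_j(w_b,r)=\pi|b_j|^2/r^2+2\pi\re(b_jc)+O(r^2).$$
The terms linear in $h$ equal $2\pi\re(b_j\bar h_{-1})/r+o(1)$ in both expressions, and cancel. Finally $|A_j(h,r)|\leq\frac12\int_{D(a_j,r)}|\nabla h|^2\to0$. We conclude by \eqref{Mres}.
\end{proof}

Suppose that $v$ maps $\partial D(a_j,r)$ to a short curve near $p$, and that its restriction to the disc has degree $\iota_j$ after capping. Bogomolny's identity gives
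\begin{equation}\label{bogo}
\frac12\int_{D(a_j,r)}|\nabla v|^2=4\pi-\widetilde A_j(v,r)+B_j .
\end{equation}
Here $\widetilde A_j$ is the signed spherical area enclosed by the curve. The term $B_j\geq0$ is twice the antiholomorphic energy if $\iota_j=1$, and twice the holomorphic energy if $\iota_j=-1$. If $\eps_n\to0$ and $(v_n-p)/\eps_n$ converges weakly to $w$ in $H^1$ of the circle, then $\eps_n^{-2}\widetilde A_j(v_n,r)\to A_j(w,r)$.

\begin{lemma}\label{L:negative}
Assume that $\MM$ takes a negative value. Then there exist $b\in(\CC\setminus\{0\})^J$ and a function $w^\sharp$, with compact support in $\DD$ and with $w^\sharp-w_b$ smooth, such that $\frac12\int_\DD|\nabla\Pi(\eps w^\sharp)|^2<4\pi J$ for all small $\eps>0$.
\end{lemma}
\begin{proof}
Choose $b$ with nonzero components and $\MM(b)<0$. Let $w^\sharp$ be $w_b$, cut off very close to $\partial\DD$. By Lemma \ref{L:renorm}, $\lim_{r\to0}\mathcal Q_r(w^\sharp)<0$. For the map $\Pi(\eps w^\sharp)$ we have $B_j\lesssim\eps^2r^2$ in \eqref{bogo}. So its energy is $4\pi J+4\eps^2(\mathcal Q_r(w^\sharp)+O(r^2))+o(\eps^2)$.
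\end{proof}

We now fix a small $r_0>0$, such that the hyperbolic discs of center $a_j$ and radius $4r_0$ are disjoint. Let $d_j$ be the hyperbolic distance to $a_j$. Let $0\leq\chi_j\leq1$ be smooth, equal to $1$ for $d_j\leq r_0$ and to $0$ for $d_j\geq2r_0$. Let
$$\varphi=1+\sum_j\chi_j(\cosh d_j-2),\qquad\mathcal A=\bigcup_j\{r_0\leq d_j\leq2r_0\}.$$
Thus $\varphi=\cosh d_j-1$ near $a_j$, and $\varphi$ is positive elsewhere. We denote by $q_j(v)$ the integral of $\chi_j$ against the pullback by $v$ of the area form of $\Sp$.

\begin{lemma}\label{L:coercive}
If the configuration is admissible, there exists $\eta>0$ with the following property. Let $v:\DD\to\Sp$ be smooth and equal to $p$ near $\partial\DD$. If $\int\varphi|\nabla v|^2+\sum_j|q_j(v)-4\pi\iota_j|\leq\eta$, then $\frac12\int|\nabla v|^2\geq4\pi J$.
\end{lemma}
\begin{proof}
Let $v_n$ be counterexamples with $\eta_n\to0$. Fix a small $r_1$ and let $\eps_n^2=\int_{\Omega_{r_1}}|\nabla v_n|^2$. Then $\eps_n\to0$, and $\eps_n>0$ by \eqref{bogo}.

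Cap $v_n$ along a circle around $a_j$ of radius between $2r_1$ and $3r_1$. This gives maps of degree $\iota_j$. Each has energy at least $4\pi$, and their total energy is at most $4\pi J+C\eps_n^2$. By Proposition \ref{P:rigid}, there exist ground states $Q_{j,n}$, concentrating at $a_j$, such that
$$\|\nabla(v_n-Q_{j,n})\|_{L^2(D(a_j,2r_1))}\lesssim\eps_n .$$
Restricting this to the annulus $r_1<|\zeta-a_j|<2r_1$, we see that their scales satisfy $\lambda_{j,n}\lesssim\eps_n$.

If $\lambda_{j,n}\approx\eps_n$, then $Q_{j,n}(\infty)\to p$. Indeed the mean of $v_n-Q_{j,n}$ at scale $\lambda_{j,n}$ tends to $0$, because both maps take values in $\Sp$. It differs from the mean on the annulus by $O(\eps_n|\log\eps_n|^{1/2})$.

After extraction, $(v_n-p)/\eps_n$ therefore converges weakly in each $H^1(\Omega_r)$ to $w=w_b+h$, for some $b\in\CC^J$ and $h\in H^1_0(\DD,\CC)$. For almost every $r<r_1$, the convergence holds weakly in $H^1$ of the circles of radius $r$, along a subsequence. By \eqref{bogo},
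$$0\geq\mathcal Q_r(w)+\frac12\Big(1-\int_{\Omega_{r_1}}|\nabla w|^2\Big).$$
The last term is nonnegative. Letting $r\to0$, we get $w=0$ from Lemma \ref{L:renorm}, and then $0\geq1/2$.
\end{proof}

\begin{lemma}\label{L:poho}
With the Hessian and the contraction taken on $\HH$,
$$-\int_{\mathcal A}\nabla^2\varphi:\mathsf T[w_b]\,dA=4\pi\MM(b).$$
\end{lemma}
\begin{proof}
Write the hyperbolic gradient of $\varphi$ as a complex function $Y$ of $\zeta$. On $\{d_j\leq r_0\}$ it is the holomorphic function $(\zeta-a_j)(1-\bar a_j\zeta)/(1-|a_j|^2)$, and it vanishes outside the discs $\{d_j\leq2r_0\}$. Since $\mathsf T$ is trace-free, the integral equals
$$4\re\int_{\mathcal A}F_+'F_-'\,\partial_{\bar\zeta}Y=-4\pi\sum_j\re\operatorname{Res}_{a_j}(F_+'F_-'Y),$$
where the left-hand side uses the flat area. The residue is $-b_jF'_{-\iota_j}(a_j)$, and we apply \eqref{Mres}.
\end{proof}

\section{Stability of admissible configurations}\label{S:stability}
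In this section the configuration is admissible and $J\geq1$. Norms in space are taken on $\HH$. For a trajectory $u$ we let
\begin{gather*}
I(\tau)=\int\varphi\,e\,dA,\qquad N(\tau)=\int_{\mathcal A}e\,dA,\qquad P(\tau)=-\int\nabla^2\varphi:\mathsf T\,dA,\\
\dd(\tau)=I(\tau)+|\HHH(\tau)-4\pi J|+\sum_j|q_j(u(\tau))-4\pi\iota_j| .
\end{gather*}
Outside $\mathcal A$, the Hessian of $\varphi$ is a multiple of the metric. Hence $|P|\lesssim N$.

\begin{prop}\label{P:stability}
For every $E_0$ there exist $\delta_0,C>0$ with the following property. Let $u$ be a trajectory that solves \eqref{WM}, has energy at most $E_0$, and is defined at all points of $\Gamma$ with $\tau_0\leq\tau\leq\tau_1$. Assume
$$\dd(\tau_0)+\|\mathbf 1_{\tau_0\leq\tau\leq\tau_1}f\|_\XX\leq\delta\leq\delta_0 .$$
Then
$$\sup_{[\tau_0,\tau_1]}\dd+\int_{\tau_0+1}^{\tau_1-1}N(\tau)\,d\tau\leq C\sqrt\delta .$$
\end{prop}

\subsection{The field between the solitons}
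Fix a nonnegative $\theta\in C_0^\infty((0,1))$ with integral $1$. For a function $h$ of $\tau$, let $h_\theta(\sigma)=\int\theta(\tau-\sigma)h(\tau)d\tau$. Let
$$\mathcal E(\sigma)=\int_\sigma^{\sigma+1}K\,d\tau+\|\mathbf 1_{\sigma\leq\tau\leq\sigma+1}f\|_\XX^2 .$$

\begin{lemma}\label{L:key}
There exist $\eta,c,C>0$ such that, if $\dd\leq\eta$ on $[\sigma,\sigma+1]$, then
$$c\,N_\theta(\sigma)\leq P_\theta(\sigma)+C\mathcal E(\sigma).$$
\end{lemma}
\begin{proof}
Choose $c$ such that $c\int_{\mathcal A}|\nabla w_b|^2\leq4\pi\MM(b)$ for all $b$. Suppose that the inequality fails for solutions $u_n$, with $\eta=1/n$ and $C=n$. By scaling we may take $\sigma=0$, and we often omit the index $n$. Since $|P|\lesssim N$, we have $\mathcal E=o(N_\theta)$. Let
$$A=\sup_{0\leq\tau\leq1}\|u(\tau)-p\|_{L^{2,\infty}},$$
where $L^{2,\infty}$ is the weak $L^2$ space.

We apply Lemma \ref{L:local} on the product of $\{0<\tau<1\}$ with a small neighborhood of $\mathcal A$. It gives $N_\theta\lesssim A^2+\mathcal E$. Hence $\mathcal E=o(A^2)$. In particular,
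\begin{equation}\label{frozen}
\sup_{0\leq\tau,\tau'\leq1}\|u(\tau)-u(\tau')\|_{L^2}=o(A).
\end{equation}

By capping and Proposition \ref{P:rigid}, $\nabla u(\tau)$ is, up to $o(1)$ in $L^2$, the sum of the gradients of $J$ ground states. This holds uniformly in $\tau$. These ground states have degrees $\iota_j$, and concentrate at the points $a_j$ with scales $\lambda_j(\tau)\to0$. The set $\{|u(\tau)-p|>1\}$ has area $\gtrsim\lambda_j(\tau)^2$. Therefore
$$\lambda:=\sup_{j,\tau}\lambda_j(\tau)\lesssim A .$$

\smallskip\noindent\emph{Step 1. An elliptic equation.}
Let $w=p\times u$, and let $G$ be the projection on $p^\perp$ of $(u-p)\times\nabla u$. We have $|p\cdot(u-p)|=\frac12|u-p|^2$ and $p\cdot\nabla u=(p-u)\cdot\nabla u$. It follows that
\begin{equation}\label{cubic}
|G|\lesssim|u-p|^2|\nabla u| .
\end{equation}
The equation gives $(\partial_\tau+1)(u\times\partial_\tau u)-\dv(u\times\nabla u)=u\times F$. Projecting on $p^\perp$, averaging in $\tau$ and using \eqref{force}, we obtain
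\begin{equation}\label{elliptic}
-\Delta_{\HH}w_\theta=\dv G_\theta+h_1+h_2,\qquad\|h_1\|_{L^1}+\|h_2\|_{L^2}\lesssim\mathcal E^{1/2}=o(A).
\end{equation}

The Green function of $\HH$ is in $L^2$. Its gradient has norm $(2\pi\sinh d)^{-1}$ at distance $d$, and so belongs to $L^{2,\infty}$. Also $\Delta_{\HH}^{-1}$ is bounded on $L^2$. Let $B=\sup_\tau\|u(\tau)-p\|_{L^4}^2$. From \eqref{frozen}, \eqref{cubic} and \eqref{elliptic},
$$\sup_\tau\|w(\tau)\|_{L^{2,\infty}}\lesssim B+o(A).$$
We have $|u-p|\lesssim|w|$ where $u\cdot p\geq0$, and the complement of this set has area $O(B^2)$. Thus $A\lesssim B$.

\smallskip\noindent\emph{Step 2. Comparison with the scales.}
The Gagliardo--Nirenberg inequality
$$\|v\|_{L^4}^2\lesssim\|v\|_{L^{2,\infty}}\|\nabla v\|_{L^2}$$
holds for compactly supported functions on $\HH$, by symmetrization from the Euclidean case. It gives $B\lesssim A$.

Apply it also to $u-p$ multiplied by logarithmic cutoffs, which vanish within distance $M\lambda_j(\tau)$ of the centers of the solitons and equal $1$ beyond $M^2\lambda_j(\tau)$. The gradient of this product has $L^2$ norm $O((\log M)^{-1/2})+o(1)$. Hence
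$$B\lesssim M^2\lambda+\big((\log M)^{-1/2}+o(1)\big)A .$$
Taking $M$ large, we obtain
$$A\approx B\approx\lambda\to0 .$$

\smallskip\noindent\emph{Step 3. Identification of the limit.}
Extract a subsequence such that each ratio $\sup_\tau\lambda_j(\tau)/A$ converges. At least one of the limits is positive.

If the $j$-th limit is positive, there exist times $\tau_n$ and points $\zeta_n\to a_j$ such that, after extraction, $u_n(\tau_n,\zeta_n+A\,\cdot)$ converges locally to a ground state $Q^j$ of degree $\iota_j$. The $L^{2,\infty}$ bound forces $Q^j(\infty)=p$. By \eqref{frozen}, we get the same limit, uniformly, if $\tau_n$ is replaced by any $\tau\in[0,1]$. The energy near $a_j$ tends to $4\pi$, so the convergence of the gradients is strong and no energy remains at other scales. In this case we let $m_j=\int_{\RR^2}G[Q^j]$. If the limit is $0$, we let $m_j=0$.

By \eqref{cubic} and Step 2, the integral of $|G|$ outside the discs of radius $M\lambda_j(\tau)$ is at most $(C/M+o(1))A$. The integral inside the $j$-th disc is $O(M\lambda_j)$. Therefore, in the flat coordinate $\zeta$,
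$$G_\theta/A\rightharpoonup\sum_jm_j\delta_{a_j}.$$
A weak limit $w_\infty\in L^{2,\infty}$ of $w_\theta/A$ thus satisfies $-\Delta w_\infty=\dv\sum_jm_j\delta_{a_j}$.

On the other hand, $-\Delta(p\times Q^j)=\dv G[Q^j]$. Rescaling this identity shows that the leading term of $p\times Q^j$ at infinity solves $-\Delta h=\dv(m_j\delta_0)$. This term is a nonzero dipole of type $\iota_j$.

So there exists $b\neq0$ such that $w_\infty-w_b$ is harmonic in $\DD$. This difference belongs to $L^{2,\infty}(\HH)$. By the mean value property it tends to $0$ at infinity, and by the maximum principle $w_\infty=w_b$.

\smallskip\noindent\emph{Step 4. Conclusion.}
By \eqref{frozen}, $w/A$ converges weakly to the time-independent function $w_b$. The second part of Lemma \ref{L:local} allows us to pass to the limit in quadratic expressions on $\mathcal A$. With Lemma \ref{L:poho},
$$A^{-2}cN_\theta\to\frac c2\int_{\mathcal A}|\nabla w_b|^2\leq2\pi\MM(b),\qquad A^{-2}P_\theta\to4\pi\MM(b)>0 .$$
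This contradicts $cN_\theta>P_\theta$.
\end{proof}

\subsection{Proof of the stability estimate}
\begin{proof}[Proof of Proposition \ref{P:stability}]
Fix $\eta$ so small that Lemmas \ref{L:coercive} and \ref{L:key} apply when $\dd\leq\eta$. Let $[\tau_0,\tau_*]\subset[\tau_0,\tau_1]$ be the maximal interval on which $\dd\leq\eta$. Let
$$k(\tau)=\int|F|\big(|\partial_\tau u|+|\nabla\varphi||\nabla u|\big)dA .$$
As in \eqref{force}, $\int k\,d\tau\lesssim\delta$. We have $\HHH'=-K+O(k)$, and $\HHH\geq4\pi J$ by Lemma \ref{L:coercive}. Hence, on $[\tau_0,\tau_*]$,
\begin{equation}\label{dissip}
|\HHH-4\pi J|\lesssim\delta,\qquad\int_{\tau_0}^{\tau_*}K\lesssim\delta,\qquad\int_{\tau_0}^{\tau_*-1}\mathcal E\lesssim\delta .
\end{equation}
For the last bound we used Minkowski's inequality on the force term.

Let $V=\int\nabla\varphi\cdot m\,dA$, so that $|V|\lesssim\sqrt K$. By \eqref{laws},
$$I'=-V+O(K+k),\qquad V'+V=P+O(K+k).$$
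The pullback of the area form is closed, so $|q_j'|\lesssim\min(N,\sqrt K)$. In particular, $I$ and $q_j$ vary by $O(\sqrt\delta)$ on any subinterval of $[\tau_0,\tau_*]$ of length at most $2$.

By Lemma \ref{L:key}, for $\tau_0\leq\sigma\leq\tau_*-1$,
$$(I_\theta-V_\theta)'+cN_\theta\lesssim\mathcal E+k_\theta .$$
We integrate, using \eqref{dissip}, $I\geq0$ and $|V_\theta|\lesssim\sqrt\delta$. This gives
$$\sup_{[\tau_0,\tau_*-1]}I_\theta+\int_{\tau_0+1}^{\tau_*-1}N\lesssim\sqrt\delta .$$
Together with the bounds on $q_j'$ and on the short-time variations, this yields $\dd\lesssim\sqrt\delta$ on $[\tau_0,\tau_*]$. If $\delta_0$ is small, it follows that $\tau_*=\tau_1$.
\end{proof}

\section{Proof of the soliton resolution}\label{S:resolution}
\subsection{Selection of an admissible configuration}
\begin{prop}\label{P:select}
Let $U\subset\XX$ be open and nonempty. There exists a singular trajectory $w$ on $[2,\infty)$, with data $(u_0,u_1)$ and without emission point, with the following properties. It solves \eqref{WM} outside its singular points, with a force $f_w\in U$ that vanishes for large $t$. It scatters, and its absorption points form an admissible configuration.
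\end{prop}
\begin{proof}
\noindent\emph{Step 1. Minimal mass.}
Let $\mathfrak m$ be the infimum of $H(T)$ over all $T$, and all $f\in U\cap\mathcal R_T$ that vanish for $t>T$. Such pairs exist by Proposition \ref{P:dense}. Take a pair $(T_0,f)$ with $H(T_0)<\mathfrak m+\epsilon$. Continue the solution by Proposition \ref{P:surgery}, with a very small cost. We obtain a singular trajectory $w$ with force $f_w\in U$ and $J$ absorption points.

For large $T$, the regularizations of $w$ on $[2,T]$ have forces that converge to $f_w$. By \eqref{closeness} and Lemma \ref{L:zero}, the limit of their masses at time $T$ tends to $4\pi J$ as $T\to\infty$. Indeed, a concentrated ground state with velocity $\ell$ at the point $x=\ell t$ has mass $4\pi$.

So $\mathfrak m\leq4\pi J$. By \eqref{mono} and \eqref{force}, $4\pi J\leq\mathfrak m+2\epsilon$. As $\epsilon$ is arbitrary, $\mathfrak m$ is a multiple of $4\pi$. Taking $\epsilon=1$, we obtain $w$ such that
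$$\mathfrak m=4\pi J .$$
Since $\det\MM\neq0$, it remains to show that $\MM$ takes no negative value. Assume that it does, and let $w^\sharp$ be given by Lemma \ref{L:negative}.

Let $T$ be large, and rescale space-time so that the time $T$ becomes $1$. Below, $o(1)$ refers to $T\to\infty$. Fix $\nu>0$ so small that, for $1\leq t\leq1+3\nu$, the lines and the support of $w^\sharp(\zeta)$ lie in $\{|x|<1-10\nu\}$.

\smallskip\noindent\emph{Step 2. Removing the radiation inside the cone.}
Let $(d_0,d_1)=\widetilde\chi\,(w-p,\partial_tw)_{\restriction t=1}$, where $\widetilde\chi=1$ for $|x|\leq1-2\nu$ and $\widetilde\chi=0$ for $|x|\geq1-\nu$. In the unscaled variables, this pair tends to $0$ in $\dot H^1\times L^2$ and is bounded in $\dot H^s\times\dot H^{s-1}$ for $s$ near $1$. This follows from Proposition \ref{P:ST}. The bound for some $s<1$ shows that the term containing $\nabla\widetilde\chi$ is $O(T^{s-1})$.

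By interpolation, the scale-invariant norm $\alpha=\|(d_0,d_1)\|_{\dot B^1_{2,1}\times\dot B^0_{2,1}}$ tends to $0$. Let $\phi_s$ be a radial mollifier supported in $\{|x|\leq s/2\}$, and
$$d(1+s)=\psi(s)\big(\phi_s*d_0+s\,\phi_s*d_1\big),$$
where $\psi=1$ near $0$ and $\psi=0$ for $s\geq\nu$. Estimating each dyadic piece separately, we get
$$\|d\|_{L^\infty_{t,x}}+\|\partial d\|_{L^\infty L^2}+\|\partial d\|_{L^1L^\infty}+\|\partial^2d\|_{L^1L^2}\lesssim\alpha .$$
Hence $Z=(p+d)/|p+d|$ has energy and cost $o(1)$. It has the same Cauchy data as $w$ on $\{t=1,\ |x|\leq1-2\nu\}$, and it equals $p$ for $t\geq1+\nu$.

\smallskip\noindent\emph{Step 3. Growing the solitons.}
Let $(s_j,z_j)$ be the time and the complex position in the frame with velocity $\ell_j$. The function $z_j/(s_j+\rho)$ is a M\"obius transform of $\zeta$ that vanishes at $a_j$. Moreover
$$\frac{s_j+\rho}{z_j}=\frac{2s_j}{z_j}-\frac{\bar z_j}{s_j+\rho}.$$
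So near the ray $\zeta=a_j$, the function $w^\sharp(\zeta)$ is the sum of a smooth function and of $c_js_j/z_j$, where $c_j\neq0$. Here and below, the term with denominator $z_j$ is conjugated if $\iota_j=-1$. For a small fixed $L$, we may thus write
$$w^\sharp(\zeta)=\sum_jc_js_j\chi(z_j/L)/z_j+h,$$
with $h$ smooth and supported in $\{|x|<1-10\nu\}$ for $1\leq t\leq1+3\nu$. We now shift each $z_j$ by $o(1)$, so that it vanishes on the $j$-th line of $w$.

On $[1+\nu,1+3\nu]$, redefine
$$Z=\Pi\Big(\eps\sum_jc_j\beta_j/z_j+\eps\,\widetilde\psi(t)h\Big).$$
Here $\beta_j=\lambda_j(s_j)\chi(z_j/L_j(s_j))$, where $\lambda_j$ vanishes up to the time $s_j^0$ at which the line crosses $t=1+3\nu/2$. Just after this time, $\lambda_j=(s_j-s_j^0)^{3/2}$ and $L_j=s_j-s_j^0$. Then both functions stay smooth and positive, with $L_j\leq L$, and $\beta_j=s_j\chi(z_j/L)$ for $t\geq1+2\nu$. The function $\widetilde\psi$ vanishes for $t\leq1+2\nu$ and equals $1$ near $1+3\nu$.

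The map $Z$ has one emission point on each line. By Lemma \ref{L:model}, its cost is $O(\eps^{1/2})+o(1)$. The mass of a map that depends only on $\zeta$ is its Dirichlet energy on $\DD$. So, for fixed $\eps$, the mass of $Z$ at time $1+3\nu$ is
\begin{equation}\label{below}
\frac12\int_\DD|\nabla\Pi(\eps w^\sharp)|^2+o(1).
\end{equation}

\smallskip\noindent\emph{Step 4. Contradiction.}
Consider the map equal to $w$ for $t\leq1$ and to $Z$ for $t\geq1$. It is $C^1$ across $\{t=1,\ |x|\leq1-2\nu\}$. We smooth this junction near the lines, and apply the construction of Proposition \ref{P:hold}, which is local near the lines. We obtain a trajectory $u'$ for $t\leq1$ and a trajectory $Z'$ on $[1,1+3\nu]$. Their Cauchy data agree on $\{t=1,\ |x|\leq1-2\nu\}$.

Let $f'$ be the force of $u'$, then that of $Z'$, then $0$. We fix $\eps$ so small that $f'\in U$ for large $T$. By Proposition \ref{P:dense}, we can approximate $f'$ by forces in $U$ that vanish after $1+3\nu$ and have smooth solutions $u$ up to this time. By Lemma \ref{L:ws}, $u$ is as close as we wish to $u'$ in energy for $t\leq1$. It is then equally close to $Z'$ on $[1,1+3\nu]\times\{|x|\leq1-5\nu\}$.

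Split the mass of $u$ with a cutoff $\chi_0(x)$, equal to $1$ for $|x|\leq1-10\nu$ and to $0$ for $|x|\geq1-5\nu$. At time $1+3\nu$, the inner part is given by \eqref{below}. The outer part is $o(1)$ at time $1$, by Lemma \ref{L:zero}. By the local form of \eqref{mono}, it increases by at most
$$C\iint_{\nabla\chi_0\neq0}|\partial u|^2+C\|(1-\chi_0)f\|_\XX=o(1),$$
where both terms are taken over $[1,1+3\nu]$. For large $T$, the total mass is therefore less than $4\pi J=\mathfrak m$. This contradicts the definition of $\mathfrak m$.
\end{proof}

\subsection{Approximate resolution on an open set of forces}
For a solution $u$, a configuration $\cc$ and a free wave $v$, let
\begin{multline*}
\mathbf d(u;\cc,v)=\limsup_{t\to\infty}\ \inf\bigg\{\Big\|\partial u(t)-\partial v(t)-\sum_j\QQ[\ell_j,S_j,\lambda_j,x_j]\Big\|_{L^2}\\
+\sum_j\frac{\lambda_j+|x_j-\ell_jt|}t\bigg\},
\end{multline*}
where the infimum is over all $\lambda_j$, $x_j$ and $S_j$ with $\det S_j=\iota_j$.

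\begin{lemma}\label{L:open}
Let $U$ and $w$ be as in Proposition \ref{P:select}. Let $\cc$ be the configuration of $w$, and $v$ the free wave to which it scatters. For every $\eta>0$ there exists a nonempty open set $U'\subset U$ such that $\mathbf d(u_f;\cc,v)\leq\eta$ for all $f\in U'\cap\GG_0$.
\end{lemma}
\begin{proof}
We choose the radius $r_0$ of Section \ref{S:form} much smaller than $\eta$. Let $\delta>0$. In this proof, $o(1)$ denotes quantities that tend to $0$ with $\delta$, uniformly in time.

\smallskip\noindent\emph{Step 1. Choice of $U'$.}
The free wave $v$ has a radiation field (see \cite{DKM}). We can therefore find $h\in C_0^\infty(\RR\times\mathbb S^1,\RR^3)$ such that $\Psi=|x|^{-1/2}h(t-|x|,x/|x|)$ satisfies $\|\partial v(t)-\partial\Psi(t)\|_{L^2}\leq\delta$ for large $t$.

For a solution $u$, let $\mathcal B(t)=\int\partial u\cdot\partial\Psi\,dx$. Let $E_j$, $\mathbf p_j$ and $\mathbf q_j$ be the integrals at time $t$ of $\chi_j(\zeta)$ against, respectively, $\frac12|\partial u|^2$, $-\partial_tu\cdot\nabla_xu$ and the pullback of the area form. We consider the relations
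\begin{equation}\label{charges}
\begin{gathered}
(E_j,\mathbf p_j,\mathbf q_j)=4\pi(\gamma_j,\gamma_j\ell_j,\iota_j)+o(1),\\
E=\tfrac12\|\partial v\|_{L^2}^2+4\pi\sum_j\gamma_j+o(1),\qquad\mathcal B=\|\partial v\|_{L^2}^2+o(1).
\end{gathered}
\end{equation}

Take $T$ large, depending on $\delta$ and $h$, and let $T_1=T^3$. Let $u^*$ be a regularization of $w$ on $[2,T_1]$, and $f^*$ its force, extended by $0$. We use \eqref{closeness} and Lemma \ref{L:zero}. If the regularization is close enough to $w$, then $f^*\in U$, the relations \eqref{charges} hold at time $T_1$, and
$$\|\mathbf 1_{t\geq T}f^*\|_\XX+\int_{\log T}^{\log T+1}\dd\,d\tau<\delta .$$
By Lemma \ref{L:ws}, there is a ball $U'\subset U$ centered at $f^*$ such that these properties hold for all smooth solutions on $[2,T_1]$ with force in $U'$.

\smallskip\noindent\emph{Step 2. Propagation.}
Let $f\in U'\cap\GG_0$ and $t\geq T_1$. We approximate $u_f$ by smooth solutions with forces in $U'$, on a time interval much longer than $t^2$. For these solutions, Proposition \ref{P:stability} applies from some $\tau_0\in[\log T,\log T+1]$. (If $J=0$ it is not needed.)

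By the local conservation laws, the variations of $E_j$, $\mathbf p_j$ and $\mathbf q_j$ between $T_1$ and $t$ are bounded by $C\int N\,d\tau+C\delta=o(1)$. The variation of $E$ is $O(\delta)$. The variation of $\mathcal B$ is $o(1)$ by Lemma \ref{L:radiation}. Passing to the limit, we see that $u=u_f$ satisfies \eqref{charges} for all $t\geq T_1$.

\smallskip\noindent\emph{Step 3. Decomposition.}
The support of $\Psi$ is disjoint from those of the $\chi_j$. So by \eqref{charges},
\begin{equation}\label{outside}
\int\Big(1-\sum_j\chi_j\Big)|\partial u-\partial\Psi|^2dx=2E-2\sum_jE_j-2\mathcal B+\|\partial\Psi\|_{L^2}^2=o(1).
\end{equation}
In particular, we may replace $\chi_j$ in \eqref{charges} by the indicator function of a set $D_j=\{d_j(\zeta)\leq r\}$, with $2r_0<r<3r_0$. We choose $r$ such that $u(t)$ can be capped along $\partial D_j$ with energy $o(1)$. The capped map has degree $\iota_j$.

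Next,
\begin{multline*}
4\pi+o(1)=\gamma_j(E_j-\ell_j\cdot\mathbf p_j)\\
=\frac{\gamma_j}2\int_{D_j}|\partial_tu+\ell_j\cdot\nabla u|^2dx+\frac{\gamma_j}2\int_{D_j}\big(|\nabla u|^2-|\ell_j\cdot\nabla u|^2\big)dx .
\end{multline*}
The last term is the Dirichlet energy of the map obtained by stretching $u(t)$ by $\gamma_j$ in the direction of $\ell_j$. It is thus at least $4\pi-o(1)$, and the first term is $o(1)$.

By Proposition \ref{P:rigid}, $\mathbf 1_{D_j}\partial u(t)$ is within $o(1)$ of some $\QQ[\ell_j,S_j,\lambda_j,x_j]$ in $L^2(\RR^2)$, with $\det S_j=\iota_j$. This forces $\lambda_j+|x_j-\ell_jt|\lesssim r_0t$. Together with \eqref{outside}, this proves the lemma for small $\delta$.
\end{proof}

\subsection{End of the proof}
\begin{proof}[Proof of the resolution in Theorem \ref{T:main}]
By Proposition \ref{P:select} and Lemma \ref{L:open}, for each $n$ there is an open dense set $U_n\subset\XX$ with the following property. For $f\in U_n\cap\GG_0$ there exist $\cc^n$, $v^n$ and $\eta_n\leq1/n$ such that
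\begin{itemize}
\item $\mathbf d(u_f;\cc^n,v^n)\leq\eta_n$;
\item moving the velocities of $\cc^n$ by at most $\sqrt{\eta_n}$ always gives an admissible configuration.
\end{itemize}
The second property can be imposed because $\eta$ is chosen after $\cc$ in Lemma \ref{L:open}. It implies that the velocities of $\cc^n$ are $\sqrt{\eta_n}$-separated.

Let $\GG=\GG_0\cap\bigcap_nU_n$, and let $f\in\GG$. The energy of $u_f$ bounds the number of solitons in $\cc^n$ and their Lorentz factors. After extraction, the number and the signs are independent of $n$, and $\ell_j^n\to\ell_j$ with $|\ell_j|<1$.

Fix $\kappa$ with $\max_j|\ell_j|<\kappa<1$. For large $t$, the energy of the free waves in $\{|x|<\kappa t\}$ is negligible. Comparing two decompositions in $\{|x|>\kappa t\}$ shows that $(v^n)$ converges in energy to a free wave $v_L$.

Now compare them in $\{|x|<\kappa t\}$, for large $n$ and much larger $n'$. Outside the discs $|x/t-\ell_j^n|\leq C\eta_n$, the energy of $u_f$ in this region is less than $\pi$. So each velocity of $\cc^{n'}$ lies within $C\eta_n$ of a velocity of $\cc^n$. Two of them cannot lie near the same $\ell_j^n$, because the disc $|x/t-\ell_j^n|\leq\sqrt{\eta_n}/2$ contains only the energy $4\pi\gamma_j+o_n(1)$.

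Hence the $\ell_j$ are distinct, and $|\ell_j-\ell_j^n|\leq C\eta_n\leq\sqrt{\eta_n}$ for large $n$. The limit configuration $\cc$ is therefore admissible. Letting $n\to\infty$, we get $\mathbf d(u_f;\cc,v_L)=0$, which is \eqref{resolution}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:occur}]
Take $w=p$, $v=0$, and the disjoint lines $x=(t-3/2)\ell_j$. In the rest frame of each line, insert $\Pi(\lambda\chi(x/L)/z)$, or its reflection if $\iota_j=-1$. Here $L$ is small and fixed. As $\lambda\to0$, these trajectories satisfy \eqref{closeness} on any bounded interval, and their cost there tends to $0$ by Lemma \ref{L:model}.

Use such a trajectory as $u^*$ in the proof of Lemma \ref{L:open}, and its Cauchy data at $t=2$ as $(u_0,u_1)$. We get an open set of small forces on which \eqref{charges} and \eqref{outside} hold for all large $t$. For $f\in\GG$ in this set, \eqref{resolution} then contains exactly one soliton in each $D_j$, of sign $\iota_j$, and no other.
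\end{proof}

\begin{proof}[Proof of Corollary \ref{C:threshold}]
The degree is conserved, since $\partial u$ is continuous in $L^2$. The angular derivative of a free wave tends to $0$ in $L^2$, so the radiation does not contribute to the degree. Hence $\sum_j\iota_j=0$.

If $J>0$, two solitons have opposite signs, and they satisfy \eqref{three}. Their total energy is at least their invariant mass, so it exceeds $4\pi\sqrt{2+2\cdot3}=8\sqrt2\,\pi$. This is impossible when $f$ is small. For the sharpness, apply Theorem \ref{T:occur} with $\iota_2=-\iota_1$, $\ell_2=-\ell_1$ and $\gamma_1$ slightly larger than $\sqrt2$.
\end{proof}

\appendix
\section{A local estimate at small energy}\label{A:local}
The following lemma is a quantitative counterpart, for the sphere, of the compactness result of \cite[Section 5]{ST2}. See \cite{Gr} for a related use of the conservation law.

\begin{lemma}\label{L:local}
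Let $O'\Subset O\Subset\{|x|<t\}$ be open sets. There exists $\eta_0>0$ with the following property. If $u:O\to\Sp$ is smooth and
$$\eta:=\|\partial u\|_{L^2(O)}+\|g[u]\|_{L^1L^2(O)}\leq\eta_0,$$
then
\begin{equation}\label{cacc}
\|\partial u\|_{L^2(O')}\lesssim\|u-p\|_{L^1(O)}+\|\nn u\|_{L^2(O)}+\|g[u]\|_{L^1L^2(O)} .
\end{equation}
Consider moreover a sequence $u_n$ with $\eta\to0$, and numbers $A_n\to0$, such that
$$\|u_n-p\|_{L^1(O)}\lesssim A_n,\qquad\|\nn u_n\|_{L^2(O)}+\|g[u_n]\|_{L^1L^2(O)}=o(A_n).$$
If $p\times u_n/A_n\to w$ in the sense of distributions, then $u_n\times\partial u_n/A_n\to\partial w$ strongly in $L^2_{\loc}(O)$.
\end{lemma}
\begin{proof}
By the local energy inequality, after shrinking $O$, we have $\|\partial u(t)\|_{L^2}\lesssim\eta$ on every time slice of $O$. This bound is scale-invariant. Consider a cube contained in $O$, rescaled to unit size. Norms are taken on this cube, and the identities below hold on a concentric cube of three quarters its size.

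\smallskip\noindent\emph{Step 1. The current is almost a gradient.}
Let $u_s=\phi_s*u$, where $\phi$ is a radial mollifier in $x$ with small support, and let $u_s'=\partial_su_s$. Then
$$\partial_s(u_s\times\partial_\mu u_s)=\partial_\mu(u_s\times u_s')+2u_s'\times\partial_\mu u_s .$$
Let $c$ be the mean of $u$. Integrating over $0<s<1$, we obtain $\omega_\mu=\partial_\mu\alpha+R_\mu$, where
\begin{align*}
\alpha&=c\times(u-p)-\int_0^1(u_s-c)\times u_s'\,ds,\\
R_\mu&=(\phi*u-c)\times\partial_\mu(\phi*u)-2\int_0^1u_s'\times\partial_\mu u_s\,ds .
\end{align*}

The function $u_s'$ is the convolution of $\nabla u$ with a rescaled kernel of mean zero. At each time, Plancherel's theorem and the embedding $L^2(\RR^2)\subset\dot B^{-1}_{\infty,2}$ give
$$\int_0^1\|u_s'\|_{L^2}^2\frac{ds}s\lesssim\|\nabla u(t)\|_{L^2}^2,\qquad\int_0^1s\|\partial u_s\|_{L^\infty}^2ds\lesssim\eta^2 .$$
Also $|u_s-c|\lesssim\eta(1+|\log s|)$. Hence
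\begin{equation}\label{gradient}
\|R\|_{L^2}+\|\alpha-c\times(u-p)\|_{L^2}\lesssim\eta\|\partial u\|_{L^2},\qquad\|\partial\alpha\|_{L^2}\lesssim\|\partial u\|_{L^2}.
\end{equation}

\smallskip\noindent\emph{Step 2. Proof of \eqref{cacc}.}
For a cutoff $\psi\geq0$, an integration by parts gives
\begin{equation}\label{null}
\int\psi\langle\omega,\omega\rangle=-\int\big(\psi g[u]+\langle\partial\psi,\omega\rangle\big)\cdot\alpha+O(\eta\|\partial u\|_{L^2}^2).
\end{equation}
Since $\nn$ is a unit timelike vector, $2|\nn u|^2-\langle\omega,\omega\rangle\approx|\partial u|^2$. We use \eqref{gradient}, the embedding $H^1_{t,x}\subset L^\infty L^2$, and the inequality $\|u-p\|_{L^2}\leq\epsilon\|\partial u\|_{L^2}+C_\epsilon\|u-p\|_{L^1}$.

Let $M$ be the right-hand side of \eqref{cacc}. For every $\epsilon>0$, if $\eta_0$ is small, we obtain on each cube $C_r\subset O$ of side $r$
$$r^5\|\partial u\|_{L^2(C_{r/2})}^2\leq\epsilon\,r^5\|\partial u\|_{L^2(C_r)}^2+C_\epsilon M^2 .$$
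Let $\Theta$ be the supremum of $r^5\|\partial u\|^2_{L^2(C_r)}$ over the cubes with $C_{2r}\subset O$. Covering $C_r$ by a fixed number of smaller cubes gives $\Theta\leq C\epsilon\Theta+C_\epsilon M^2$. Thus $\Theta\lesssim M^2$, and \eqref{cacc} follows.

\smallskip\noindent\emph{Step 3. Strong convergence.}
Note that $c\to p$. By \eqref{cacc} and \eqref{gradient}, $\alpha/A_n\to w$ strongly and $\omega/A_n\to\partial w$ weakly in $L^2_{\loc}$. In particular $\Box w=0$ and $\nn w=0$. Passing to the limit in \eqref{null},
$$A_n^{-2}\int\psi\langle\omega,\omega\rangle\to-\int\langle\partial\psi,\partial w\rangle\cdot w=\int\psi\langle\partial w,\partial w\rangle .$$
So the integral of the positive definite form of Step 2 converges to its value at the weak limit. Hence the convergence is strong.
\end{proof}

\section{Propagation of the radiation}\label{A:radiation}
\begin{lemma}\label{L:radiation}
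Let $h\in C_0^\infty(\RR\times\mathbb S^1,\RR^3)$ and $\Psi=|x|^{-1/2}h(t-|x|,x/|x|)$. Let $u$ be a trajectory that solves \eqref{WM}, with $E+\|f\|_\XX\leq E_0$. Let $\mathcal B(t)=\int\partial u\cdot\partial\Psi\,dx$. For large $T$ and all $t\geq T$,
$$|\mathcal B(t)-\mathcal B(T)|\leq C(h,E_0)T^{-1/4}+C\|\partial_t\Psi(T)\|_{L^2}\|\mathbf 1_{t\geq T}f\|_\XX .$$
\end{lemma}
\begin{proof}
All integrals in $x$ are over a shell $\{|t-r|\leq M\}$, $r=|x|$, that contains the support of $\Psi$. Let
$$\mu(t)=\int\big(|(\partial_t+\partial_r)u|^2+r^{-2}|\partial_\theta u|^2\big)dx .$$
The energy identity bounds the flux through each cone $\{t-r=\text{const}\}$. Hence $\int\mu\,dt\lesssim1$.

Since $u=p$ for $r\geq t-1$, integration in $r$ gives $\int|u-p|^2r\,d\theta\lesssim1$ on each circle of the shell. The Sobolev inequality on these circles then gives
\begin{equation}\label{L4}
\int|u-p|^4dx\lesssim\mu^{1/2}+t^{-1}.
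\end{equation}
As $p\cdot\partial u=(p-u)\cdot\partial u$, the component of $h$ along $p$ contributes $O(t^{-1/2})$ to $\mathcal B$. We may therefore assume that $h\perp p$.

Let $\xi=p\times\partial_t\Psi$. Both $\Box\Psi$ and $\Box\xi$ are $O(t^{-5/2})$. Integrating by parts,
$$\widetilde{\mathcal B}(t):=\int\big(\xi\cdot\omega_0-\partial_t\xi\cdot(p\times u)\big)dx=\mathcal B(t)+O(t^{-1/2}).$$
Let $G_\mu$ be the projection on $p^\perp$ of $(u-p)\times\partial_\mu u$. Then
$$\widetilde{\mathcal B}'(t)=\int\big(\langle\partial\xi,G\rangle-\Box\xi\cdot(p\times u)+\xi\cdot g[u]\big)dx .$$
The functions $(\partial_t+\partial_r)\xi$ and $r^{-1}\partial_\theta\xi$ are $O(t^{-3/2})$. As in \eqref{cubic},
$$|\langle\partial\xi,G\rangle|\lesssim|u-p|^2\big(t^{-1/2}|(\partial_t+\partial_r)u|+t^{-3/2}|\partial u|\big).$$
By \eqref{L4}, the terms of $\widetilde{\mathcal B}'$ other than the force are bounded by
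$$C\big(t^{-1/2}\mu^{3/4}+t^{-1}\mu^{1/2}+t^{-3/2}\big).$$
By H\"older's inequality, the integral of this over $t\geq T$ is $O(T^{-1/4})$.
\end{proof}

\end{document}
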